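\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathbb{X}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sub}{sub}
\DeclareMathOperator{\dem}{dem}

\begin{document}

\title[Long symmetric basic sequences]{Long symmetric basic sequences in finite-dimensional normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B07, 46B09, 46B15}
\keywords{Symmetric basic sequence, subsymmetric basic sequence, democracy, Dvoretzky's theorem, Alon--Milman theorem}

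\begin{abstract}
We determine, up to the constant in the exponent, how long a symmetric basic sequence can be found in every $n$-dimensional normed space. For each $K>1$ and all large $n$, every such space contains a $K$-symmetric basic sequence of length at least $n^{1/(15\log\log n)}$, while some of them contain no $K$-subsymmetric basic sequence longer than $n^{8/\log\log n}$. The first estimate improves the bound $\exp(c\sqrt{\log n})$ given by the Alon--Milman theorem, and the second shows that no power of $n$ is attainable. We also find the dependence on $K$, and we prove that every subsymmetric sequence of length $n$ has an almost symmetric sequence of disjoint blocks whose length is a power of $n$. The main tool is a dichotomy theorem for finite families of vectors.
\end{abstract}

\maketitle

\section{Introduction and background}\label{intro}

\noindent Let $\XX$ be a real normed space. A basic way of describing $\XX$ is to look for sequences in it whose linear combinations are insensitive to the signs and the positions of the coefficients. We recall three degrees of this property. Let $K\ge1$, and let $(y_j)_{j=1}^k$ be non-zero vectors in $\XX$. The sequence is \emph{$K$-symmetric} if
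\begin{equation}\label{eq:def}
\norm{\sum_{j=1}^r\theta_ja_j\,y_{\phi(j)}}\le K\norm{\sum_{j=1}^r a_j\,y_{\psi(j)}}
\end{equation}
for all $r\le k$, all scalars $a_j$, all signs $\theta_j=\pm1$ and all one-to-one maps $\phi,\psi\colon\{1,\dots,r\}\to\{1,\dots,k\}$. It is \emph{$K$-subsymmetric} if \eqref{eq:def} holds for increasing maps, and \emph{$K$-superdemocratic} if \eqref{eq:def} holds whenever $|a_j|=1$ for all $j$. Each property implies the next one, and all three pass to subsequences. Subsymmetric sequences are unconditional, hence linearly independent.

For infinite sequences the existence questions have negative answers. Tsirelson's space \cite{Ts} contains no subsymmetric basic sequence, and the space of Gowers and Maurey \cite{GM} contains no unconditional one. Moreover, subsymmetry is strictly weaker than symmetry \cite{Ga}. Albiac, Ansorena, Dilworth and Kutzarova \cite{AADK} studied the gap between the two notions by means of a dichotomy. It separates the sequences generated by a fixed pattern of large coefficients from those which dominate a block sequence with uniformly small coefficients. They asked whether a space can have a unique subsymmetric basic sequence which is not symmetric, and such spaces were found in \cite{CDKM,DKSS}.

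Finite symmetric sequences always exist, and the existence question becomes quantitative. Let $\sym(n,K)$ be the largest $k$ such that every $n$-dimensional normed space contains $k$ linearly independent vectors forming a $K$-symmetric sequence. Define $\sub(n,K)$ and $\dem(n,K)$ in the same way for subsymmetric and superdemocratic sequences. Thus
\[
\sym(n,K)\le\sub(n,K)\le\dem(n,K)\le n .
\]

Let us review what is known about these numbers. Milman's form of Dvoretzky's theorem (see \cite{MS}) gives almost Euclidean subspaces of dimension $c\log n$, and of dimension a power of $n$ under a cotype assumption. Amir and Milman \cite{AmM1,AmM2} began the systematic search for longer unconditional and symmetric sequences, using concentration of measure. Gowers obtained nearly optimal results in two cases. A basis equivalent to that of $\ell_p^n$, $p<\infty$, has an almost symmetric block basis of length of order $n/\log n$ \cite{Go1}. Unit vectors $x_1,\dots,x_n$ whose Rademacher average is at least $n^{1/p}$, $p<2$, have one of length of order $n^{2/p-1}/\log n$ \cite{Go2}.

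These theorems do not apply to spaces close to $\ell_\infty^n$. For arbitrary spaces, the best estimate known to us comes from the theorem of Alon and Milman \cite{AlM} (see also \cite{Ta1}). It says that every $n$-dimensional space contains a $(1+\varepsilon)$-isomorphic copy of $\ell_2^k$ or of $\ell_\infty^k$ with
\begin{equation}\label{eq:AM}
k\ge\exp\big(c(\varepsilon)\sqrt{\log n}\big).
\end{equation}
This is sharp for those two spaces, as $\ell_p^n$ with $p=\sqrt{\log n}$ shows. But $\ell_p^n$ is itself symmetric, so it says nothing against a much better bound for $\sym(n,K)$. We know of no earlier upper bound below a power of $n$. This leaves two natural questions.

\begin{problem}\label{pr:1}
What is the order of growth of $\sym(n,K)$? Is it at least a power of $n$?
\end{problem}

\begin{problem}\label{pr:2}
Can subsymmetric sequences be much longer than symmetric ones, either in the worst space of dimension $n$ or in an individual space?
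\end{problem}

We answer both. Our main result, Theorem~\ref{thm:main}, states that for every $K>1$ and all sufficiently large $n$,
\[
n^{\frac1{15\log\log n}}\le\sym(n,K)\le\sub(n,K)\le\dem(n,K)\le n^{\frac8{\log\log n}} .
\]
Theorem~\ref{thm:K} gives the order of the logarithms of the three numbers uniformly in $K\ge2$. Theorem~\ref{thm:subsym} shows that in each individual space the lengths of the longest subsymmetric and symmetric sequences are polynomially related.

In Section~\ref{sec:dich} we prove a dichotomy theorem for finite families of vectors. As in \cite{AADK}, we distinguish between norms carried by a few coordinates and norms which are spread out. Either a random partition of the family produces a symmetric sequence of length $m$, or we can essentially take the square root of the constant in its upper $\ell_\infty$-estimate, at the price of dividing the number of vectors by $m^5$. James's classical blocking argument \cite{Ja} takes the square root of the number of vectors at each step, and this difference accounts for the gain over \eqref{eq:AM}. The use of random signs and rearrangements to produce symmetry comes from \cite{AmM1,AmM2,Go1,Go2}, and our starting family is obtained as in \cite{AlM,Ta1}. In Section~\ref{sec:appl} we iterate the dichotomy about $\log\log n$ times. We then show that this many steps are needed, using an iterated $\ell_p$-sum whose exponent doubles from each level to the next.

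Throughout, $\log$ is the natural logarithm, $[m]=\{1,\dots,m\}$, and $B_{\XX^*}$ is the dual unit ball. The letters $\theta_i$ denote signs. Under an expectation they are independent and uniformly distributed. Besides the inequalities of Khintchine and Hoeffding, we use three standard results.

\begin{enumerate}[label=\textbf{(T\arabic*)}]
\item\label{T1} (Dvoretzky--Rogers, Milman; see \cite[Chapters 3--5]{MS}.) Every $n$-dimensional normed space $\XX$ has a Euclidean norm $|\cdot|\ge\norm{\cdot}$ and an orthonormal basis $(e_i)_{i=1}^n$ with $\norm{e_i}\ge1/4$ for $i\le\lceil n/2\rceil$. Put $\gamma=\EE\norm{\sum_ig_ie_i}$, where the $g_i$ are independent standard Gaussians. For each $\delta>0$ there is $\eta(\delta)>0$, depending only on $\delta$, such that $\XX$ contains a $(1+\delta)$-isomorphic copy of $\ell_2^m$ whenever $m\le\eta(\delta)\gamma^2$.

\item\label{T2} (Contraction principle; \cite[Theorem 4.12]{LT}.) For every bounded set $S\subseteq\RR^I$, with $I$ finite,
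\[
\EE\sup_{u\in S}\Big|\sum_i\theta_i|u_i|\Big|\le2\,\EE\sup_{u\in S}\Big|\sum_i\theta_iu_i\Big| .
\]

\item\label{T3} (Talagrand's inequality; \cite{Ta2}, \cite[Chapter 4]{Le}.) There is an absolute constant $C_0$ with the following property. If $\xi=(\xi_i)_{i\in I}$ has independent coordinates with values in $[-1,1]$, and $G\colon\RR^I\to\RR$ is convex and $\sigma$-Lipschitz for the Euclidean norm, then
\[
\PP\big(|G(\xi)-\EE G(\xi)|>t\big)\le C_0\exp\big(-t^2/(C_0\sigma^2)\big),\quad t>0 .
\]
\end{enumerate}

\section{A dichotomy for finite families of vectors}\label{sec:dich}

\noindent Let $(x_i)_{i\in I}$ be a finite family in a normed space $\XX$. It need not be linearly independent. For $A\subseteq I$ put
\[
H(A)=\max_{|a_i|\le1}\norm{\sum_{i\in A}a_ix_i}=\max_{f\in B_{\XX^*}}\sum_{i\in A}|f(x_i)| .
\]
The first maximum is attained at a choice of signs, and $H$ is monotone and subadditive.

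\begin{definition}
Given positive numbers $N$ and $R$, the family $(x_i)_{i\in I}$ is an \emph{$(N,R)$-system} if $|I|\ge N$, $\norm{x_i}\ge1$ for all $i$, and $H(I)\le R$.

A \emph{sequence of signed blocks} of $(x_i)_{i\in I}$ is a sequence of the form $y_j=c\sum_{i\in A_j}\theta_ix_i$, where the sets $A_j$ are pairwise disjoint and $c>0$ does not depend on $j$.
\end{definition}

Signed blocks of signed blocks are again signed blocks. We will often use the following observation. Suppose that $A_1,\dots,A_q$ are disjoint, $H(A_j)\ge s>0$ for all $j$, and $H(\bigcup_jA_j)\le R$. Then, for suitable signs,
\begin{equation}\label{eq:block}
\Big(s^{-1}\sum_{i\in A_j}\theta_ix_i\Big)_{j=1}^q\ \text{ is a $(q,R/s)$-system.}
\end{equation}

\subsection{Extracting subsystems}
The three lemmas in this subsection are known, and we include their short proofs. The first is James's argument \cite{Ja}.

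\begin{lemma}\label{lem:James}
Let $m$ and $q$ be positive integers and let $0<\delta<1$. Every $(m^q,(1+\delta)^q)$-system has a sequence of $m$ signed blocks which is $\frac{1+\delta}{1-\delta}$-symmetric.
\end{lemma}

\begin{proof}
If $q>1$, choose $m^{q-1}$ disjoint sets of $m$ indices. Either one of them satisfies $H(A)\le1+\delta$, or \eqref{eq:block} gives an $(m^{q-1},(1+\delta)^{q-1})$-system. By induction we reach an $(m,1+\delta)$-system $(y_j)_{j=1}^m$ of signed blocks.

Let $y=\sum_ja_jy_j$ with $|a_i|=\norm{a}_\infty=1$. Then $\norm{y}\le1+\delta$ and $\norm{2a_iy_i-y}\le1+\delta$. The second inequality gives $\norm y\ge1-\delta$.
\end{proof}

The second one is a diagonal dominance argument of the kind used in \cite{AlM,Ta1}. By a \emph{$\rho$-random subset} of $I$ we mean a set that contains each index independently with probability $\rho$.

\begin{lemma}\label{lem:diag}
Every $(N,R)$-system has a $2R$-symmetric subfamily with at least $N/(8R)$ elements.
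\end{lemma}

\begin{proof}
Pick $f_i\in B_{\XX^*}$ with $f_i(x_i)\ge1$, and let $J$ be a $\rho$-random subset of $I$ with $\rho=1/(4R)$. Call $i$ good if $i\in J$ and $\sum_{j\in J\setminus\{i\}}|f_i(x_j)|\le1/2$. This sum is independent of the event $i\in J$ and has mean at most $1/4$. So $i$ is good with probability at least $\rho/2$, and for some $J$ the set $A$ of good indices has at least $N/(8R)$ elements. For $a\in\RR^A$, applying $f_i$ at an index where $|a_i|$ is largest gives
\[
\tfrac12\norm a_\infty\le\norm{\sum_{j\in A}a_jx_j}\le R\norm a_\infty.\qedhere
\]
\end{proof}

The third one is Talagrand's selection argument \cite{Ta1}, which rests on an inequality of Gin\'e and Zinn \cite{GZ}. For a $\rho$-random subset $J$ of $I$, independent of the signs, set
\[
d(I,\rho)=\EE\norm{\sum_{i\in J}\theta_ix_i}.
\]
By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\PP\big(|J|\ge\rho|I|/2\big)\ge3/4\quad\text{if }\rho|I|\ge16 .
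\end{equation}

\begin{lemma}\label{lem:select}
If $\rho|I|\ge16$, there is $A\subseteq I$ with
\[
|A|\ge\rho|I|/2\quad\text{and}\quad H(A)\le2\rho H(I)+8\,d(I,\rho).
\]
\end{lemma}

\begin{proof}
Let $\chi_i$ be the indicator of the event $i\in J$. Symmetrization and \ref{T2} give
\begin{align*}
\EE H(J)&\le\rho H(I)+\EE\sup_{f\in B_{\XX^*}}\sum_i(\chi_i-\rho)|f(x_i)|\\
&\le\rho H(I)+2\,\EE\sup_{f\in B_{\XX^*}}\Big|\sum_i\theta_i\chi_i|f(x_i)|\Big|
\le\rho H(I)+4\,d(I,\rho).
\end{align*}
The result follows from Markov's inequality and \eqref{eq:cheb}.
\end{proof}

\subsection{Symmetric sequences generated by a random partition}
Fix an absolute constant $m_0\ge50$ such that
\begin{equation}\label{eq:m0}
C_0(2m^2+1)^m\exp(-m^2/C_0)<1,\quad m\ge m_0 .
\end{equation}
We show that a random partition into $m$ classes is symmetric as soon as small sets of indices are negligible in comparison with a single class. The splitting of functionals into an $\ell_1$ part and an $\ell_2$ part is familiar from the study of Rademacher series \cite{DM}.

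\begin{proposition}\label{prop:random}
Let $m\ge m_0$ be an integer, $0<\delta\le1/10$ and $s>0$. Suppose that $(x_i)_{i\in I}$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item\label{r:a} $H(A)\le s$ whenever $|A|\le m^4$;
\item\label{r:b} $H(I)\le m^2s$;
\item\label{r:c} $s\le\delta\,d(I,1/m)$.
\end{enumerate}
Then $(x_i)_{i\in I}$ has a $(1+20\delta)$-symmetric sequence of $m$ signed blocks.
\end{proposition}

\begin{proof}
Choose independently, for each $i\in I$, a uniform sign $\theta_i$ and a uniform label $\pi(i)\in[m]$. Put $y_j=\sum_{\pi(i)=j}\theta_ix_i$. For $a\in\RR^m$ let $\xi(a)=(\theta_ia_{\pi(i)})_{i\in I}$ and
\[
Z(a)=\norm{\sum_{j=1}^ma_jy_j}=\norm{\sum_{i\in I}\xi_i(a)x_i},\qquad F(a)=\EE Z(a).
\]
The seminorm $F$ is invariant under permutations and changes of sign of the coordinates. Its value at each unit vector is $d(I,1/m)$. Hence, by \ref{r:c},
\begin{equation}\label{eq:Flow}
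\delta F(a)\ge s\norm a_\infty .
\end{equation}

Given $f\in B_{\XX^*}$, let $u_f\in\RR^I$ be obtained from $(f(x_i))_{i\in I}$ by replacing $m^4$ coordinates of largest modulus with zero (all of them if $|I|\le m^4$). By \ref{r:a}, the deleted part has $\ell_1$-norm at most $s$, and therefore $\norm{u_f}_\infty\le s/m^4$. By \ref{r:b},
\[
\norm{u_f}_2^2\le\norm{u_f}_\infty\norm{u_f}_1\le s^2/m^2 .
\]
So $G(\xi)=\sup_{f\in B_{\XX^*}}\langle u_f,\xi\rangle$ is convex and $(s/m)$-Lipschitz. Moreover, for every outcome,
\begin{equation}\label{eq:ZG}
|Z(a)-G(\xi(a))|\le s,\quad a\in[-1,1]^m .
\end{equation}

For fixed $a\in[-1,1]^m$ the coordinates of $\xi(a)$ are independent and lie in $[-1,1]$. By \ref{T3} and \eqref{eq:ZG},
\[
\PP\big(|Z(a)-F(a)|>3s\big)\le C_0\exp(-m^2/C_0).
\]
The grid $[-1,1]^m\cap m^{-2}\mathbb Z^m$ has $(2m^2+1)^m$ points. By \eqref{eq:m0}, there is an outcome for which $|Z-F|\le3s$ on the whole grid. By \ref{r:b}, both $Z$ and $F$ are $m^2s$-Lipschitz for the supremum norm, so $|Z-F|\le5s$ on $[-1,1]^m$. Now \eqref{eq:Flow} and homogeneity give
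\[
(1-5\delta)F(a)\le Z(a)\le(1+5\delta)F(a),\quad a\in\RR^m .
\]
Since $(1+5\delta)/(1-5\delta)\le1+20\delta$, the proof is complete.
\end{proof}

\subsection{The dichotomy theorem}
When Proposition~\ref{prop:random} cannot be applied, either \ref{r:a} or \ref{r:c} fails. At the threshold $s=\delta\sqrt R$, each of these failures improves the system.

\begin{theorem}\label{thm:dich}
Let $m\ge m_0$ be an integer and $0<\delta\le1/10$. Suppose that $\XX$ contains an $(N,R)$-system with $N\ge m^5$ and $\delta^{-2}\le R\le m^2$. Then:
\begin{enumerate}[label=(\alph*)]
\item\label{d:a} Either $\XX$ contains a $(1+20\delta)$-symmetric sequence of length $m$, or
\item\label{d:b} $\XX$ contains an $(N/m^5,\sqrt R/\delta)$-system.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(x_i)_{i\in I}$ be the system and put $s=\delta\sqrt R\ge1$. Take a maximal collection $A_1,\dots,A_q$ of pairwise disjoint subsets of $I$ with $|A_j|\le m^4$ and $H(A_j)>s$. If $q\ge N/(2m^4)$, then \eqref{eq:block} gives \ref{d:b}, because $R/s=\sqrt R/\delta$.

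Otherwise $I'=I\setminus\bigcup_jA_j$ has at least $N/2$ elements. By maximality, $H(A)\le s$ for every $A\subseteq I'$ with $|A|\le m^4$. Also $H(I')\le R\le m^2s$. If $d(I',1/m)\ge\sqrt R$, then Proposition~\ref{prop:random} applies to $(x_i)_{i\in I'}$ and gives \ref{d:a}.

Finally, suppose that $d(I',1/m)<\sqrt R$. Since $|I'|/m\ge16$, Lemma~\ref{lem:select} yields $A\subseteq I'$ with $|A|\ge N/(4m)$ and
\[
H(A)\le 2R/m+8\sqrt R\le10\sqrt R\le\sqrt R/\delta .
\]
Thus \ref{d:b} holds.
\end{proof}

\subsection{The case when the sequence is subsymmetric}
If $H(A)$ is essentially determined by $|A|$, a single step suffices and the loss is only polynomial. This contrasts with the infinite case, where a subsymmetric sequence may span a space without symmetric basic sequences \cite{CDKM}.

\begin{theorem}\label{thm:subsym}
Given $K\ge1$ and $\varepsilon>0$, there are $c>0$ and $n_0$ with the following property. Every $K$-superdemocratic sequence of length $n\ge n_0$ has a $(1+\varepsilon)$-symmetric sequence of at least $n^c$ signed blocks. In particular, this holds for every $K$-subsymmetric sequence.
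\end{theorem}

\begin{proof}
Assume that $\varepsilon\le1$ and put $\delta=\varepsilon/20$. Fix an integer $q$ with $(1+\delta)^q\ge2K^2/\delta$, and let $m=\lfloor(n/2)^{1/(q+5)}\rfloor$. For large $n$ we have $m\ge\max\{m_0,4K/\delta\}$. It suffices to find $m$ blocks.

Let $(x_i)_{i\in I}$ be the sequence and put $\lambda(t)=\max_{|A|\le t}H(A)$. By superdemocracy,
\begin{equation}\label{eq:dem}
\norm{\sum_{i\in A}\theta_ix_i}\ge\lambda(|A|)/K
\end{equation}
for all $A\subseteq I$ and all signs. Set $r=\lceil n/(2m)\rceil\ge m^{q+4}$ and $s=\delta\lambda(r)/(2K)$. By \eqref{eq:cheb} and \eqref{eq:dem}, $d(I,1/m)\ge\lambda(r)/(2K)=s/\delta$. By subadditivity, $H(I)\le2m\lambda(r)\le m^2s$. So, if $\lambda(m^4)\le s$, Proposition~\ref{prop:random} gives the blocks.

If $\lambda(m^4)>s$, take $m^q$ disjoint sets of cardinality $m^4$. By \eqref{eq:dem}, each of them satisfies $H(A)>s/K$. Their union has at most $r$ elements, so its $H$-value is at most $\lambda(r)=2Ks/\delta$. By \eqref{eq:block} we obtain an $(m^q,2K^2/\delta)$-system of signed blocks, and Lemma~\ref{lem:James} finishes the proof.
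\end{proof}

\section{Symmetric and subsymmetric basic sequences in $n$-dimensional spaces}\label{sec:appl}

\noindent We first iterate the dichotomy in an arbitrary space. Then we construct the spaces which show that the resulting estimate has the right order.

\subsection{Iterating the dichotomy}

\begin{proposition}\label{prop:iterate}
Let $0<\delta\le1/10$, and let $m\ge m_1(\delta):=\max\{m_0,1/\delta,1/\eta(\delta)\}$ and $t\ge0$ be integers. Let $\XX$ have dimension $n$, where $\sqrt n\ge m^{5t+1}$. If $\XX$ contains no $(1+20\delta)$-symmetric sequence of length $m$, then it contains an $(N_t,R_t)$-system, where
\[
N_t=\frac{\sqrt n}{4m^{5t}},\qquad R_t=\delta^{-2}(\delta m)^{2^{1-t}} .
\]
\end{proposition}

\begin{proof}
Take $(e_i)_{i=1}^n$ and $\gamma$ as in \ref{T1}. If $\gamma\ge m$, then $\eta(\delta)\gamma^2\ge m$ and $\XX$ contains a $(1+\delta)$-isomorphic copy of $\ell_2^m$, contrary to our assumption. So $\gamma<m$.

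Let $I=[\lceil n/2\rceil]$, $x_i=4e_i$ and $\rho=n^{-1/2}$. Then $\norm{x_i}\ge1$, $H(I)\le4\sqrt n$ and $\rho|I|\ge16$. By Jensen's inequality,
\[
d(I,\rho)\le4\,\EE\norm{\sum_{i=1}^n\theta_ie_i}\le4\sqrt{\pi/2}\,\gamma\le6m .
\]
Lemma~\ref{lem:select} gives $A\subseteq I$ with $|A|\ge\sqrt n/4$ and $H(A)\le8+48m\le m^2$. This is an $(N_0,R_0)$-system.

For $0\le u<t$ we have $N_u\ge m^5$ and $\delta^{-2}\le R_u\le m^2$. Moreover, $N_{u+1}=N_u/m^5$ and $R_{u+1}=\sqrt{R_u}/\delta$. We conclude by applying Theorem~\ref{thm:dich} $t$ times.
\end{proof}

\subsection{Iterated $\ell_p$-sums with doubling exponents}
Fix integers $m\ge2$ and $L\ge1$. Put $p_l=2^l$ and define
\[
\XX_0=\RR,\qquad\XX_l=\ell_{p_l}^m(\XX_{l-1}),\quad1\le l\le L .
\]
The space $\XX_L$ has dimension $m^L$, and its unit vector basis is $1$-unconditional. We regard its coordinates as the leaves of the complete $m$-ary tree of height $L$. The leaves have height $0$ and the root has height $L$. If $v$ is a node of height $l$, we denote by $\norm x_v$ the $\XX_l$-norm of the restriction of $x$ to the leaves below $v$. Clearly $\norm x_v\le\norm x$.

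\begin{lemma}\label{lem:tree}
Let $0\le l\le L$.
\begin{enumerate}[label=(\alph*)]
\item\label{t:a} For $x\in\XX_L$ we have $\norm x\le m^{1/p_l}\max_v\norm x_v$, where $v$ runs over the nodes of height $l$.
\item\label{t:b} If $v$ has height $l$ and $z_1,\dots,z_r\in\XX_L$, then
\[
\max_{\theta_j=\pm1}\Big\Vert\sum_{j=1}^r\theta_jz_j\Big\Vert_v\ge\frac12\Big(\sum_{j=1}^r\norm{z_j}_v^{p_l}\Big)^{1/p_l}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{t:a} Passing from height $i-1$ to height $i$ multiplies the maximum by at most $m^{1/p_i}$, and $\sum_{i>l}1/p_i\le1/p_l$.

\ref{t:b} This is clear for $l=0$. Let $p=p_l\ge2$. By Jensen's inequality and Khintchine's inequality in each coordinate,
\[
\EE\Big\Vert\sum_j\theta_jz_j\Big\Vert_v
\ge\Big\Vert\,\EE\Big|\sum_j\theta_jz_j\Big|\,\Big\Vert_v
\ge\frac12\Big\Vert\Big(\sum_j|z_j|^p\Big)^{1/p}\Big\Vert_v .
\]
All the exponents used in $\norm\cdot_v$ are at most $p$. Hence Minkowski's inequality, applied at each height, bounds the last norm from below by $(\sum_j\norm{z_j}_v^p)^{1/p}$.
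\end{proof}

The next theorem concerns arbitrary vectors of $\XX_L$. They need not be disjointly supported, nor even linearly independent.

\begin{theorem}\label{thm:example}
If $\XX_L$ contains a $K$-superdemocratic sequence of length $m^{11}$, then
\[
K\ge\frac{m^{1/2^L}}{7L^2}.
\]
\end{theorem}

\begin{proof}
Put $k=m^{11}$ and $r=m^4$, and let $(z_j)_{j=1}^k$ be the sequence. Set
\[
M=\max\Big\{\Big\Vert\sum_{j\in A}\theta_jz_j\Big\Vert\colon|A|=r,\ \theta_j=\pm1\Big\}>0 .
\]
It suffices to find $B\subseteq[k]$ with $|B|=r$ and signs such that
\begin{equation}\label{eq:goal}
\Big\Vert\sum_{j\in B}\theta_jz_j\Big\Vert\le7L^2m^{-1/p_L}M .
\end{equation}

Put $\tau_l=2Mr^{-1/p_l}$. Say that $j$ is \emph{heavy} at a node $v$ of height $l$ if $\norm{z_j}_v>\tau_l$, and \emph{light} at $v$ otherwise. By Lemma~\ref{lem:tree}\,\ref{t:b}, fewer than $r$ indices are heavy at any given node. For a node $v$ of positive height, let $C_v$ be the set of indices that are heavy at some child of $v$. Then $|C_v|\le mr$.

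We first choose $B$. At least $k/2$ indices are light at the root. Let $B$ be uniformly distributed among the sets of $r$ such indices. A given set of $L$ indices is contained in $B$ with probability at most $(2r/k)^L$. Therefore
\[
\PP\big(|B\cap C_v|\ge L\big)\le(2mr^2/k)^L=(2/m^2)^L\le m^{-L}.
\]
There are fewer than $m^L$ nodes of positive height. So we can fix $B$ with $|B\cap C_v|<L$ for all of them.

Next we decompose the vectors. Given $j\in B$ and a leaf $\omega$, follow the path from $\omega$ to the root, and let $l(j,\omega)$ be the height of the first node at which $j$ is light. Such a node exists because $j$ is light at the root. Write $z_j=\sum_{l=0}^Lz_j^{(l)}$, where $z_j^{(l)}$ is the restriction of $z_j$ to $\{\omega\colon l(j,\omega)=l\}$.

Let $l\ge1$ and let $v$ be a node of height $l$. If $\Vert z_j^{(l)}\Vert_v\ne0$, then $j$ is light at $v$ and heavy at a child of $v$. Thus $\Vert z_j^{(l)}\Vert_v\le\tau_l$ and $j\in B\cap C_v$. By Lemma~\ref{lem:tree}\,\ref{t:a}, for every choice of signs,
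\begin{equation}\label{eq:high}
\Big\Vert\sum_{j\in B}\theta_jz_j^{(l)}\Big\Vert\le m^{1/p_l}L\tau_l=2LMm^{-3/p_l}\le2LMm^{-1/p_L}.
\end{equation}

It remains to choose the signs. Every coordinate of $z_j^{(0)}$ has modulus at most $\tau_0=2M/r$. By Hoeffding's inequality, for each leaf $\omega$,
\[
\PP\Big(\Big|\sum_{j\in B}\theta_jz_j^{(0)}(\omega)\Big|>5LMm^{-3/2}\Big)\le2\exp(-25L^2m/8)<m^{-L}.
\]
So there are signs for which none of these $m^L$ events occurs. For these signs, Lemma~\ref{lem:tree}\,\ref{t:a} gives
\begin{equation}\label{eq:low}
\Big\Vert\sum_{j\in B}\theta_jz_j^{(0)}\Big\Vert\le5LMm^{-1/2}\le5LMm^{-1/p_L}.
\end{equation}
Adding \eqref{eq:low} and the $L$ inequalities \eqref{eq:high} gives \eqref{eq:goal}.
\end{proof}

Given $n\ge2$ and $L\ge1$, take $m=\lceil n^{1/L}\rceil$ and any $n$-dimensional subspace of $\XX_L$. Theorem~\ref{thm:example} shows that
\begin{equation}\label{eq:upper}
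\dem(n,K)<\lceil n^{1/L}\rceil^{11}\quad\text{whenever}\quad n^{1/(L2^L)}>7L^2K .
\end{equation}

\subsection{The length of the longest symmetric sequence}
We can now answer Problem~\ref{pr:1}. Together with Theorem~\ref{thm:subsym}, the next result also answers Problem~\ref{pr:2}.

\begin{theorem}\label{thm:main}
For every $K>1$ there is $n_0$ such that, for $n\ge n_0$,
\[
n^{\frac1{15\log\log n}}\le\sym(n,K)\le\sub(n,K)\le\dem(n,K)\le n^{\frac8{\log\log n}} .
\]
\end{theorem}

\begin{proof}
For the lower bound we may assume that $K\le2$. Put $\delta=(K-1)/20$ and fix an integer $q$ with $(1+\delta)^q\ge3\delta^{-2}$. Let
\[
m=\lceil n^{1/(15\log\log n)}\rceil,\qquad t=\lceil\log_2\log n\rceil .
\]
As $n\to\infty$,
\[
(5t+q+1)\log m=\Big(\frac1{3\log2}+o(1)\Big)\log n,
\]
and $1/(3\log 2)<1/2$. So for large $n$ we have $\sqrt n\ge m^{5t+q+1}$ and $m\ge m_1(\delta)$.

Suppose that an $n$-dimensional space $\XX$ contains no $K$-symmetric sequence of length $m$. By Proposition~\ref{prop:iterate} it contains an $(N_t,R_t)$-system. Here $N_t\ge m^q$. Since $2^{1-t}\log m\le1$, we also have $R_t\le e\,\delta^{-2}\le(1+\delta)^q$. Lemma~\ref{lem:James} then gives a $K$-symmetric sequence of length $m$, a contradiction.

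For the upper bound take $L=\lceil1.4\log\log n\rceil$. Then $2^L\le2(\log n)^{0.98}$, so the condition in \eqref{eq:upper} holds for large $n$. Since $11/1.4<8$, we get $\dem(n,K)\le2^{11}n^{11/L}\le n^{8/\log\log n}$ for large $n$.
\end{proof}

The same arguments give the dependence on the constant. In particular, sequences of polynomial length can be guaranteed exactly when $K$ is at least a power of $n$.

\begin{theorem}\label{thm:K}
There are absolute constants $c,C>0$ such that, for all $n\ge2$ and $K\ge2$,
\[
c\,\Lambda\le\log\sym(n,K)\le\log\dem(n,K)\le C\Lambda,
\]
where
\[
\Lambda=\frac{\log n}{\log\big(2+\frac{\log n}{\log K}\big)} .
\]
\end{theorem}

\begin{proof}
Write $Q=\log n/\log K$. If $Q<8$, the upper bound follows from $\dem(n,K)\le n$. If $Q\ge8$, let $L=\lfloor\log_8Q\rfloor$. Then $Q\ge8^L\ge4L^22^L$, so
\[
n^{1/(L2^L)}\ge K^{4L}>7L^2K .
\]
In particular $n^{1/L}\ge2$, and \eqref{eq:upper} gives $\dem(n,K)\le n^{22/L}$. This is the required upper bound.

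An Auerbach basis of a two-dimensional subspace is $2$-symmetric, so $\sym(n,K)\ge2$. Hence it suffices to prove the lower bound when $\Lambda$ exceeds an absolute constant. If $K<800^2$, it follows from Theorem~\ref{thm:main} applied with constant $2$.

Let $K\ge800^2$ and $\delta=1/20$. Let $t\ge0$ be the least integer with $2^t\ge4Q$, and put $m=\lfloor n^{1/(10t+8)}\rfloor$. Since $10t+8\le70\log(2+Q)$, for large $\Lambda$ we have $m\ge m_1(\delta)$ and $\log m\ge\Lambda/140$. Moreover, $\sqrt n\ge m^{5t+4}$. By Proposition~\ref{prop:iterate}, an $n$-dimensional space contains either a $2$-symmetric sequence of length $m$ or an $(N_t,R_t)$-system. In the second case,
\[
N_t\ge m^4/4\ge8mR_t\quad\text{and}\quad2R_t\le800\,n^{2^{1-t}}\le800\sqrt K\le K .
\]
So Lemma~\ref{lem:diag} gives a $K$-symmetric sequence of length $m$.
\end{proof}

\begin{remark}
The dual basis of a $K$-symmetric basis is $K$-symmetric. Hence the estimates for $\sym(n,K)$ in Theorems~\ref{thm:main} and \ref{thm:K} also describe the largest quotient with a $K$-symmetric basis that can be found in every $n$-dimensional space.
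\end{remark}

Symmetric sequences are unconditional, so Theorem~\ref{thm:main} improves \eqref{eq:AM} for unconditional sequences as well. The upper bound does not carry over, since $\XX_L$ has a $1$-unconditional basis. This also shows that superdemocracy cannot be replaced by unconditionality in Theorem~\ref{thm:subsym}. We leave the following question open.

\begin{problem}
Are there $K$ and $c>0$ such that every $n$-dimensional normed space contains a $K$-unconditional basic sequence of length at least $n^c$?
\end{problem}

\end{document}
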